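\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\Pj}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\p}{\partial}
\newcommand{\db}{\overline{\partial}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

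\title{On local moduli of birational minimal models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Extending closed forms order by order, we show that birational projective manifolds with semiample canonical bundles have isomorphic Kuranishi spaces and $K$-equivalent Kuranishi families. The same holds for any two projective crepant resolutions of a projective variety. This proves Wang's conjecture on local moduli for good minimal models and for flops between manifolds, in every dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A birational class can contain many minimal models, and one would like to know what they have in common. C.-L. Wang conjectured \cite[\S4]{Wa} that $K$-equivalent projective manifolds have canonically isomorphic local deformation spaces, and that their local universal families are $K$-equivalent over the common base. We prove this for good minimal models and for crepant resolutions, adapting the power series method of Rao--Wan--Zhao \cite{RWZ}.

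\begin{theorem}\label{main}
Let $X\dashrightarrow X'$ be a birational map of smooth complex projective varieties. Assume one of the following.
\begin{enumerate}[$(a)$]
\item $K_X$ and $K_{X'}$ are semiample.
\item The map commutes with surjective morphisms $f:X\to Y$ and $f':X'\to Y$ with connected fibres onto a normal projective variety, $K_X$ and $K_{X'}$ are $\Q$-linearly trivial over $Y$, and a general fibre of $f$ has finite fundamental group.
\end{enumerate}
Then:
\begin{enumerate}[$(i)$]
\item For every Artinian local $\C$-algebra $A$, the groupoids of deformations of $X$ and of $X'$ over $A$ are canonically equivalent. Corresponding deformations agree on the open set where the birational map is an isomorphism.
\item There is an isomorphism of the Kuranishi spaces of $X$ and $X'$, as germs of possibly non-reduced complex spaces, under which the two Kuranishi families are joined by a finite chain of simultaneous flops. In particular, they are $K$-equivalent over the base.
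\end{enumerate}
\end{theorem}

Here $X$ and $X'$ are \emph{$K$-equivalent} if their canonical divisors have the same pull-back to a common resolution. A \emph{simultaneous flop} over a germ $S$ is a diagram $\cX\to\cZ\leftarrow\cX^+$ of proper flat families over $S$, with normal Gorenstein fibres, in which both arrows are small bimeromorphic morphisms on every fibre. Both arrows then pull back $\omega_{\cZ/S}$ to the relative canonical bundle.

Condition $(b)$ holds when $f$ and $f'$ are crepant resolutions, since the general fibre is then a point. Together with the base point free theorem, this gives:

\begin{corollary}
The conclusions of Theorem \ref{main} hold in every dimension for
\begin{enumerate}[$(i)$]
\item birational smooth minimal models of general type;
\item any two projective crepant resolutions of a projective variety, in particular the two sides of any flop between smooth projective varieties;
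\item $K$-equivalent weak Fano manifolds.
\end{enumerate}
\end{corollary}

For threefolds, Wang's conjecture goes back to Koll\'ar--Mori \cite[\S\S11--12]{KM92}, whose proof uses the classification of three-dimensional terminal singularities. For hyperk\"ahler manifolds see Huybrechts \cite{Hu}. In higher dimensions, de Fernex--Hacon \cite[Theorem 4.1]{dFH} and Koll\'ar \cite{Ko21} showed how steps of the minimal model program extend in families with reduced base. Such results do not determine a Kuranishi space, which can be arbitrarily singular and non-reduced already for manifolds of general type \cite{Va}. To our knowledge, Theorem \ref{main} was open in every dimension $n\geq4$, even for minimal models of general type.

The abundance conjecture, whose proof has been announced in \cite{OA}, says that $(a)$ holds for every pair of birational smooth minimal models. We do not use that preprint. We also do not prove Wang's conjecture for arbitrary $K$-equivalences, and the following remains open.

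\begin{question}
Does Theorem \ref{main} hold for a $K$-equivalence with $K_X$ not nef which is not a composite of maps of type $(b)$?
\end{question}

Our approach is as follows. The minimal model program can carry a family through a flop when the base is a smooth curve, but an obstructed infinitesimal deformation is not induced from any family with smooth base. We show that this difficulty disappears locally over $Y$, where $Y$ is the base of the Iitaka fibration in case $(a)$. The reason is a Bogomolov--Tian--Todorov theorem over an affine base.

\begin{theorem}[=Theorem \ref{btt}]\label{btt0}
Let $X$ be a smooth variety of dimension $n$, $g:X\to\Af^N$ a projective morphism, and $\Omega$ a nowhere vanishing regular $n$-form. Then the deformations of the triple $(X,g,\Omega)$ are unobstructed.
\end{theorem}

The proof follows the scheme by which \cite{RWZ} extends closed forms. One transports a form by the exponential of the contraction with a Beltrami differential $\varphi$. A comparison of types and orders leaves obstruction equations in only two bidegrees, and these are solved by a ``mild'' $\p\db$-lemma in a single degree. The form we use is
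\[
e^{\langle\xi,\,g_A-g\rangle}\,e^{\iota_\varphi}u,
\]
where $u$ deforms $\Omega$, $g_A$ deforms $g$, and $\xi_1,\dots,\xi_N$ are auxiliary variables. Its closedness for a twisted differential encodes at once the integrability of $\varphi$ and the holomorphy of $g_A$ and of the volume form. The mild lemma comes from Saito's strictness theorem \cite{Sa}.

The principle that obstructions vanish in de Rham cohomology is well known; see \cite{Cl,IM}. Twisted de Rham complexes were used for the unobstructedness of Landau--Ginzburg models in \cite{KKP}. In Section \ref{sec:crep} we deduce from Theorem \ref{btt0} that crepant resolutions of affine Calabi--Yau varieties are unobstructed, with no assumption on the singular locus.

Throughout, $A$ denotes an Artinian local $\C$-algebra with maximal ideal $\fm_A$. A \emph{small extension} is a surjection $A\to A'$ whose kernel $I$ satisfies $\fm_AI=0$. Varieties may be disconnected, but have pure dimension. We write $\cA^{p,q}(X)$ for the smooth $(p,q)$-forms on $X$.

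\section{Deformation and $K$-equivalence}

This section collects the facts on deformations and flops that we need.

\subsection{Deformation theory}

Let $X$ be a complex $n$-manifold. For a vector-valued form $\psi=\eta\otimes v$ put $\iota_\psi\alpha=\eta\wedge(v\lrcorner\alpha)$. If $\varphi\in\cA^{0,1}(X,T_X)\otimes\fm_A$, then $\iota_\varphi$ is an even derivation, so $e^{\iota_\varphi}$ is an automorphism of the algebra of $A$-valued forms.

\begin{proposition}[{\cite[Theorem 3.4]{LRY}; see also \cite[\S2]{RWZ}}]
With this sign convention,
\begin{equation}\label{ext}
e^{-\iota_\varphi}\circ d\circ e^{\iota_\varphi}
=d+\p\iota_\varphi-\iota_\varphi\p+\iota_{\db\varphi-\frac12[\varphi,\varphi]}.
\end{equation}
\end{proposition}

Both sides are derivations, so the formula can be checked on functions and on the forms $dz^i$, $d\bar z^i$.

We use the standard Dolbeault description of deformations \cite{Ma}. An analytic deformation $X_A$ is given by a $\varphi$ with $\db\varphi=\frac12[\varphi,\varphi]$. Its holomorphic functions are the smooth $A$-valued functions $G$ with $\db G=\iota_\varphi\p G$. Its relative holomorphic $n$-forms are the closed forms $e^{\iota_\varphi}u$ with $u\in\cA^{n,0}\otimes A$. For a projective variety, algebraic and analytic deformations over $A$ are equivalent by GAGA.

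Now let $W$ be a normal variety and $j:U\hookrightarrow W$ an open subset whose complement has codimension at least two.

\begin{definition}
A deformation $U_A$ of $U$ \emph{extends to $W$} if it is the restriction of a deformation of $W$ over $A$.
\end{definition}

This property is preserved by any base change $A\to A'$.

\begin{lemma}\label{hartogs}
\begin{enumerate}[$(i)$]
\item If $W_A$ restricts to $U_A$, then $\cO_{W_A}=j_*\cO_{U_A}$. Hence extensions are unique, and isomorphisms over $U$ extend uniquely.
\item $U_A$ extends to $W$ if and only if $j_*\cO_{U_A}\to j_*\cO_U=\cO_W$ is surjective. In particular, the question is local on $W$.
\item Let $W^\circ\to W$ be a $\mu_m$-torsor, and $U^\circ_A\to U_A$ the unique lift of the induced \'etale cover of $U$. If $U_A^\circ$ extends to $W^\circ$, then $U_A$ extends to $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part $(i)$ follows from $j_*\cO_U=\cO_W$ by induction on the length of $A$. It gives the necessity in $(ii)$.

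For sufficiency, consider the left exact functor $F(P)=j_*(\cO_{U_A}\otimes_AP)$ on finite $A$-modules. If $F(A)\to F(\C)$ is onto, induction on length shows that $F(A)\otimes_AP\to F(P)$ is onto for every $P$. So $F$ is exact, and $F=F(A)\otimes_A(-)$. Thus $F(A)$ is flat over $A$ with reduction $\cO_W$, and it defines the extension.

For $(iii)$, take a function on an affine open subset of $W$. Lift its pull-back to $U_A^\circ$, average the lift over $\mu_m$, and apply $(ii)$.
\end{proof}

Over a smooth base it is enough to test extension on lines.

\begin{lemma}\label{lines}
Let $R=\C[[t_1,\dots,t_r]]$, with maximal ideal $\fm$, and let $U_k$ be compatible deformations of $U$ over $R/\fm^k$. Suppose that for every $\lambda\in\C^r$ and every $k$, the deformation $U_{\lambda,k}$ over $\C[t]/(t^k)$ obtained by setting $t_i=\lambda_it$ extends to $W$. Then every $U_k$ extends to $W$.
\end{lemma}

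\begin{proof}
We may assume that $W$ is affine. The obstruction to lifting a function from $U_k$ to $U_{k+1}$ lies in $H^1(U,\cO_U)\otimes\fm^k/\fm^{k+1}$. It is thus a homogeneous polynomial of degree $k$ with values in $H^1(U,\cO_U)$. Its value at $\lambda$ is the obstruction to lifting the induced function from $U_{\lambda,k}$ to $U_{\lambda,k+1}$. This value is zero: by Lemma \ref{hartogs}$(i)$, these two schemes have the same functions as their extensions, which are affine. So every function on $W$ lifts to all orders, and Lemma \ref{hartogs}$(ii)$ applies.
\end{proof}

\subsection{Chains of flops}\label{sec:chain}

In case $(a)$ of Theorem \ref{main}, let $Y$ be the $\Proj$ of the common canonical ring, and let $f,f'$ be the morphisms to $Y$. In both cases there are then an integer $m\geq2$ and a line bundle $M$ on $Y$ with $\cO_X(mK_X)\cong f^*M$. In case $(a)$ we take $m$ so divisible that $M$ is very ample.

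Kawamata \cite[Theorem 1]{Ka} proved that a birational map between $\Q$-factorial terminal varieties, projective over $Y$ and with canonical divisors nef over $Y$, is a composite of flops over $Y$. So we have a chain over $Y$
\begin{equation}\label{chain}
X=X_0\longrightarrow Z_0\longleftarrow X_1\longrightarrow Z_1\longleftarrow\cdots\longleftarrow X_l=X'
\end{equation}
of small projective crepant birational morphisms, with every $X_i$ terminal. On each $X_i$ with $i<l$ there is a Cartier divisor $H_i$, ample over $Z_i$, such that the strict transform of $-H_i$ on $X_{i+1}$ is $\Q$-Cartier and ample over $Z_i$.

If $K_{X_i}$ is Cartier, the contraction theorem \cite[Theorem 3.25]{KM98} shows that $K_{Z_i}$ is Cartier, and hence so is $K_{X_{i+1}}$. Canonical singularities are Cohen--Macaulay, so all members of \eqref{chain} are normal and Gorenstein. They share an open subset $U$ whose complement has codimension at least two in each of them.

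Let $V\subset Y$ be an affine open set on which $M$ has a generator $s$. For each member $W$ of \eqref{chain}, the bundle $\cO_W(mK_W)$ is the pull-back of $M$, since this is true on $U$. Taking the $m$-th root of $s$ gives a $\mu_m$-torsor $W^\circ$ over the preimage of $V$ in $W$, with $K_{W^\circ}$ trivial. These torsors agree over $U$, and they form a chain
\begin{equation}\label{chain0}
X^\circ=X_0^\circ\longrightarrow Z_0^\circ\longleftarrow X_1^\circ\longrightarrow\cdots\longleftarrow X_l^\circ
\end{equation}
with the properties listed for \eqref{chain}. We write $U^\circ$ for the preimage of $U$.

\section{A twisted mild lemma and modification}

We prepare the two inputs of the main proof, one from Hodge theory and one from the minimal model program.

\subsection{The twisted mild lemma}\label{sec:mild}

Let $X$ be a smooth variety of dimension $n$ and $g=(g_1,\dots,g_N):X\to\Af^N$ a projective morphism. On forms with coefficients in $\C[\xi]=\C[\xi_1,\dots,\xi_N]$ consider the differential
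\[
d_g=d+\sum_i\xi_i\,dg_i\wedge{}.
\]
For $r\geq0$ it preserves the complexes with terms
\[
\cF_r^p=\Omega_X^p\otimes\C[\xi]_{\leq r+p-n},\qquad
\cA_r^k=\bigoplus_{p+q=k}\cA^{p,q}(X)\otimes\C[\xi]_{\leq r+p-n}.
\]
Here the subscript bounds the degree, and a negative bound gives the zero space. The complex $\cF_r$ can be formed with regular or with holomorphic forms; we write $\cF_r^{\rm an}$ for the latter. By the Dolbeault lemma, $\cA_r^\bullet$ computes the hypercohomology of $\cF_r^{\rm an}$.

The following statement plays the role that the mild $\p\db$-lemma has in \cite{RWZ}.

\begin{proposition}\label{mild}
\begin{enumerate}[$(i)$]
\item If an element of $\cA_1^{n+1}$ lies in $d_g\cA_r^n$ for some $r\geq1$, then it lies in $d_g\cA_1^n$.
\item The comparison map $\mathbb H^{n+1}(X,\cF_1)\to\mathbb H^{n+1}(X^{\rm an},\cF_1^{\rm an})$ is injective.
\end{enumerate}
\end{proposition}

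\begin{proof}
Let $\mathcal D$ be the sheaf of differential operators on $\Af^N$, with coordinates $y_i$, and identify $\xi_i$ with $\p/\p y_i$. The union $\cF$ of the $\cF_r$ is then the relative de Rham complex $\Omega_X^\bullet\otimes_{g^{-1}\cO}g^{-1}\mathcal D$. Up to a shift, $Rg_*\cF$ is the direct image of the right $\mathcal D_X$-module $\omega_X$, and the $\cF_r$ give its Hodge filtration.

Right multiplication makes each $\cF_r$ a complex of $g^{-1}\cO$-modules. It has a finite filtration whose graded pieces are shifts of coherent $\cO_X$-modules. Hence $R^kg_*\cF_r$ is coherent, and by GAGA for $g$ and the five lemma its analytification is $R^kg_*\cF_r^{\rm an}$. Since the base is affine and Stein,
\[
\mathbb H^k(X,\cF_r)=\Gamma(\Af^N,R^kg_*\cF_r),\qquad
\mathbb H^k(X^{\rm an},\cF_r^{\rm an})=\Gamma(\C^N,R^kg_*\cF_r^{\rm an}).
\]
Sections of a coherent algebraic sheaf inject into those of its analytification. This proves $(ii)$.

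Saito's theorem \cite[Th\'eor\`eme 5.3.1]{Sa} says that the filtered direct image of a polarizable Hodge module under a projective morphism is strict. For $\omega_X$ this means that $R^kg_*\cF_r^{\rm an}\to R^kg_*\cF^{\rm an}$ is injective for all $k$ and $r$. So $R^{n+1}g_*\cF_1^{\rm an}\to R^{n+1}g_*\cF_r^{\rm an}$ is injective. Taking global sections gives $(i)$.
\end{proof}

\subsection{Flops of formal families}

The next result is a formal version of \cite[Theorem 4.1]{dFH}, and Step 3 below follows the argument given there.

\begin{proposition}\label{flop}
Let $X\xrightarrow{c}Z\leftarrow X^+$ be small projective birational morphisms of normal varieties, with $X$ terminal and $K_X$ trivial. Let $H$ be a $c$-ample Cartier divisor such that the strict transform of $-H$ on $X^+$ is $\Q$-Cartier and ample over $Z$. Let $U$ be a common open subset with complement of codimension at least two in all three varieties.

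If $X_{(k)}$, $k\geq1$, are compatible deformations of $X$ over $\C[t]/(t^k)$, then their restrictions to $U$ extend to $Z$ and to $X^+$.
\end{proposition}

\begin{proof}
By Lemma \ref{hartogs}$(ii)$ we may assume that $Z$ is irreducible and closed in $\Af^N=\Spec\C[x]$. Kawamata--Viehweg vanishing gives $H^i(X,\cO_X)=0$ for $i>0$. So functions on $X$ lift to $X_{(k)}$, and the restrictions to $U$ extend to $Z$. It remains to treat $X^+$. Fix $k$.

\emph{Step 1: algebraization.}
Replace $H$ by a very ample multiple with $H^1(X,\cO_X(H))=0$. The line bundle $\cO_X(H)$, its sections and the coordinates $x$ lift compatibly to all orders. Put $B=\C[x][[t]]$. By Grothendieck's existence theorem, the formal deformation is the completion of a closed subscheme of some $\Pj^e_B$, flat over $\C[[t]]$.

Let $F_1,\dots,F_a$ be homogeneous generators of its saturated ideal. The homogeneous coordinate ring has no $t$-torsion. So a finite set of homogeneous generators for the relations among the $F_i$ modulo $t$ lifts to relations
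\begin{equation}\label{syz}
\sum_iP_{ji}F_i=0 .
\end{equation}
These are finitely many polynomial equations in the coefficients of the $F_i$ and $P_{ji}$.

By Artin--Popescu approximation \cite[Tag 0AH5]{St}, a solution in $B$ can be approximated modulo $t^k$ by one in the henselization of $\C[x,t]$ along $(t)$. We obtain an \'etale $\C[x,t]$-algebra $B'$ with $B'/tB'=\C[x]$, and homogeneous polynomials $F_i'$, $P'_{ji}$ over $B'$ which satisfy \eqref{syz} and agree with $F_i$, $P_{ji}$ modulo $t^k$.

Let $\cX\subset\Pj^e_{B'}$ be defined by the $F_i'$. All relations among these equations modulo $t$ lift, so $t$ is a nonzerodivisor on $\cX$. By construction, $\cX$ modulo $t^k$ is $X_{(k)}$.

\emph{Step 2: the flip of the total space.}
We will repeatedly invert elements of $1+tB'$. This does not change $\cX$ modulo $t^k$, and by properness it removes any closed subset of $\cX$ disjoint from $X=\{t=0\}$. So we may assume that $\cX$ is irreducible, normal and Gorenstein.

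Since $H^1(\cX,\cO)/t$ injects into $H^1(X,\cO_X)=0$, we may also assume that $H^1(\cX,\cO)=0$. Then $\cZ=\Spec H^0(\cX,\cO)$ has fibre $Z$ over $t=0$. By Zariski's main theorem, the exceptional locus of $\cX\to\cZ$ meets $X$ exactly in the exceptional locus of $c$. Thus $\cX\to\cZ$ is an isomorphism near $U$, and we may assume that it is small.

The direct image of $\cO_\cX(-1)$ on the affine variety $\cZ$ is invertible at the generic point of $Z$. So $\cO_\cX(-1)$ has a section whose divisor $D$ does not contain $X$. For small rational $\epsilon>0$ the pair $(X,\epsilon D|_X)$ is terminal. By inversion of adjunction \cite[Theorem 5.50]{KM98} we may assume that $(\cX,X+\epsilon D)$ is plt. Since $K_X+\epsilon D|_X\sim_\Q-\epsilon H$, we may also assume that $-(K_\cX+\epsilon D)$ is ample over $\cZ$.

By \cite[Theorem 1.2]{BCHM}, the klt pair $(\cX,\epsilon D)$ has a log canonical model $(\cX^+,\epsilon D^+)$ over $\cZ$. It is small over $\cZ$ and is isomorphic to $\cX$ near $U$.

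\emph{Step 3: its central fibre.}
The divisor $T$ of $t$ on $\cX^+$ is the strict transform of $X$. Discrepancies do not decrease from $(\cX,X+\epsilon D)$ to $(\cX^+,T+\epsilon D^+)$, by \cite[Lemma 3.38]{KM98}. So the second pair is plt, and $T$ is normal \cite[Proposition 5.51]{KM98}. The scheme $\{t=0\}\subset\cX^+$ is generically reduced and has no embedded points, so it equals $T$.

Write $(K_{\cX^+}+T+\epsilon D^+)|_T=K_T+\Delta$, where $\Delta\geq0$ is the different. Restricting the inequality of discrepancies to the strict transform of $X$ in a common log resolution gives, for each prime divisor $E\subset T$,
\[
a(E,X,\epsilon D|_X)\leq a(E,T,\Delta)\leq0 .
\]
As $(X,\epsilon D|_X)$ is terminal, $E$ is not exceptional over $X$. Hence $T\to Z$ is small.

The divisor $K_T+\Delta$ is ample over $Z$, and it is $\Q$-linearly equivalent to $-\epsilon H$ on $U$. Therefore
\[
T=\Proj\bigoplus_{j\geq0}H^0(U,\cO_U(-jH))=X^+ .
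\]
So $\cX^+$ modulo $t^k$ is a deformation of $X^+$ which agrees with $X_{(k)}$ on $U$.
\end{proof}

\section{Power series proof of the main theorem}

We first construct formal deformations locally over $Y$. We then carry them through the chain \eqref{chain}, and finally pass to convergent families.

\subsection{Obstruction equations and their solution}

Let $g:X\to\Af^N$ be as in Subsection \ref{sec:mild}, and let $\Omega$ be a nowhere vanishing regular $n$-form on $X$. A deformation of $(X,g,\Omega)$ over $A$ consists of a deformation $X_A$, functions on $X_A$ lifting the $g_i$, and a relative $n$-form lifting $\Omega$.

\begin{theorem}\label{btt}
For every surjection $A\to A'$, each deformation of $(X,g,\Omega)$ over $A'$ lifts to $A$.
\end{theorem}

\begin{proof}
We may assume that $A\to A'$ is a small extension with kernel $I$.

\emph{Step 1: reduction to the analytic problem.}
Lifts of the triple exist over affine open subsets, and the underlying schemes of two such lifts are isomorphic. The usual comparison on overlaps gives a class in $\mathbb H^2\otimes I$ of the complex, placed in degrees $0$ and $1$,
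\[
T_X\longrightarrow\Omega_X^n\oplus\cO_X^N,\qquad
v\longmapsto\bigl(L_v\Omega,\,v(g_1),\dots,v(g_N)\bigr).
\]
This class vanishes exactly when a global lift exists. We have
\[
d_g(v\lrcorner\Omega)=L_v\Omega+\sum_i\xi_i\,v(g_i)\,\Omega,
\]
so the complex is $\cF_1$ up to a shift, and the class lies in $\mathbb H^{n+1}(X,\cF_1)\otimes I$.

Its image in analytic hypercohomology is the obstruction to lifting the associated analytic triple. By Proposition \ref{mild}$(ii)$, it suffices to find an analytic lift.

\emph{Step 2: one equation for three obstructions.}
Describe the analytic triple over $A'$ by a Beltrami differential, $N$ smooth functions and an $(n,0)$-form. Lift these arbitrarily to
\[
\varphi\in\cA^{0,1}(X,T_X)\otimes\fm_A,\qquad
G_i=g_i+h_i,\qquad u\in\Omega+\cA^{n,0}(X)\otimes\fm_A,
\]
where $h_i\in\cA^{0,0}(X)\otimes\fm_A$. The three errors
\[
a=\db\varphi-\tfrac12[\varphi,\varphi],\qquad
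b_i=\db G_i-\iota_\varphi\p G_i,\qquad
c=\db u+\p\iota_\varphi u
\]
have coefficients in $I$. By \eqref{ext}, the data define a deformation of the triple over $A$ if all the errors vanish. Set
\[
\Theta=e^{\langle\xi,h\rangle}\,e^{\iota_\varphi}u,\qquad
\langle\xi,h\rangle=\sum_i\xi_ih_i .
\]
The $h_i$ are nilpotent, so $\Theta$ is a polynomial in $\xi$. Thus $\Theta\in\cA_r^n\otimes A$ for some $r\geq1$, and
\[
d_g\Theta=e^{\langle\xi,h\rangle}\Bigl(d\,e^{\iota_\varphi}u+\sum_i\xi_i\,dG_i\wedge e^{\iota_\varphi}u\Bigr).
\]
Formula \eqref{ext} gives $d\,e^{\iota_\varphi}u=e^{\iota_\varphi}(c+\iota_au)$. Also $e^{-\iota_\varphi}dG_i=\p G_i+b_i$, and $\p G_i\wedge u=0$ by type. Hence $dG_i\wedge e^{\iota_\varphi}u=e^{\iota_\varphi}(b_i\wedge u)$.

Since $\fm_AI=0$, both exponentials act as the identity on these terms, and $u$ may be replaced by $\Omega$. We obtain
\begin{equation}\label{obs}
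d_g\Theta=\iota_a\Omega+c+\sum_i\xi_i\,b_i\wedge\Omega .
\end{equation}
Only the bidegrees $(n-1,2)$ and $(n,1)$ survive, and the right side lies in $\cA_1^{n+1}\otimes I$. Its terms are separated by their types and by the monomials in $\xi$. As $\Omega$ has no zeros, $d_g\Theta=0$ if and only if $a$, $c$ and all $b_i$ vanish.

\emph{Step 3: the correction.}
Apply a $\C$-linear projection $A\to I$ to \eqref{obs}. It shows that the right side lies in $d_g\cA_r^n\otimes I$. By Proposition \ref{mild}$(i)$, it equals $d_g\Upsilon$ for some $\Upsilon\in\cA_1^n\otimes I$. Write
\[
\Upsilon=\iota_\psi\Omega+w+\sum_i\xi_ie_i\,\Omega,
\]
where $\psi$ is a Beltrami differential, $w$ is an $(n,0)$-form and the $e_i$ are functions, all with coefficients in $I$.

Replace $(\varphi,h_i,u)$ by $(\varphi-\psi,\,h_i-e_i,\,u-w)$. This changes nothing over $A'$. Because $\fm_AI=0$, it replaces $\Theta$ by $\Theta-\Upsilon$, which is $d_g$-closed. By Step 2 the new data define the required lift.
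\end{proof}

\subsection{Extension of pluricanonical forms}

In case $(a)$ we need the Iitaka fibration to deform along with $X$. This is Levine's extension theorem \cite{Le}. We prove it over an arbitrary Artinian base by the same method, together with the cyclic cover argument for injectivity in \cite{EV}.

\begin{lemma}\label{levine}
Let $X$ be a smooth projective variety and let $|mK_X|$ be base point free, with $m\geq2$. For every deformation $X_A$, each section of $\cO_X(mK_X)$ lifts to a section of $\omega_{X_A/A}^{\otimes m}$.
\end{lemma}

\begin{proof}
By Bertini's theorem it suffices to lift a section $s$ with smooth, possibly empty, divisor. Let $\pi:T\to X$ be the cyclic cover defined by $s$, let $\Sigma\subset T$ be the preimage of that divisor with its reduced structure, and let $\tau=s^{1/m}$ be the tautological $n$-form on the smooth projective variety $T$.

In local coordinates with $s=z_1(dz)^m$ and $z_1=w^m$, we have $\tau=mw^m\,dw\wedge dz_2\wedge\cdots\wedge dz_n$. So multiplication by $\tau/s$ is an isomorphism $\pi^*\cO_X(mK_X)\cong\omega_T$. It induces an injection
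\begin{equation}\label{inj}
H^1(X,\cO_X(mK_X))\hookrightarrow H^1(T,\omega_T).
\end{equation}

Let $A\to A'$ be a small extension with kernel $I$, and suppose that $s$ has been lifted over $A'$. Choose local lifts $s_\beta$ over $A$, and write $s_\beta-s_\gamma=e_\gamma-e_\beta$, where the $e_\beta$ are smooth sections of $\cO_X(mK_X)\otimes I$. The forms $\db e_\beta$ glue to a form $o$ which represents the obstruction, up to sign.

On $T\setminus\Sigma$, the section $s_\beta$ has a unique $m$-th root $\tau_\beta$ lifting $\tau$. It is a relative holomorphic $n$-form, hence a closed $A$-valued form. On overlaps, $\tau_\beta-\tau_\gamma=\frac1m(s_\beta-s_\gamma)\,\tau/s$. So the forms $\tau_\beta+\frac1me_\beta\,\tau/s$ glue to a form on $T\setminus\Sigma$, whose differential is $\frac1m\eta$ with $\eta=o\wedge\tau/s$.

Thus $\eta$ is a smooth closed $(n,1)$-form on $T$ which is exact on $T\setminus\Sigma$. Its class lies in the image of the Gysin map $H^{n-1}(\Sigma,\C)\to H^{n+1}(T,\C)$, tensored with $I$. The group $\mu_m$ acts trivially on this image, but it acts on $\eta$ by a nontrivial character. Hence $\eta$ is exact on $T$, and so $\db$-exact by Hodge theory. By \eqref{inj} the obstruction vanishes. Induction on the length of $A$ finishes the proof.
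\end{proof}

\subsection{The formal equivalence}

\begin{proposition}\label{formal}
Under either hypothesis of Theorem \ref{main}, let $X_A$ be a deformation of $X$. Its restriction $U_A$ to $U$ extends to every member of the chain \eqref{chain}.
\end{proposition}

\begin{proof}
By Lemma \ref{hartogs}$(ii)$ and $(iii)$, it suffices to cover $Y$ by affine open sets $V$ as in Subsection \ref{sec:chain}, and to extend $U_A^\circ$ to every member of \eqref{chain0}. Let $X_A^\circ$ be the induced deformation of $X^\circ$. Let $\Omega=s^{1/m}$ on $X^\circ$, and let $g:X^\circ\to\Af^N$ be the projective morphism given by a closed embedding $V\subset\Af^N$.

We claim that, for suitable choices, $g$ and $\Omega$ lift to $X_A^\circ$.

In case $(a)$, take a basis $s_0,\dots,s_N$ of $H^0(Y,M)$. Let $V=\{s_0\neq0\}$, $s=s_0$ and $g_i=s_i/s_0$. By Lemma \ref{levine} all the $s_i$ lift to $X_A$. The ratios of the lifts give a lift of $g$, and an $m$-th root of the lift of $s_0$ gives a lift of $\Omega$. Such sets $V$ cover $Y$.

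In case $(b)$, a general fibre of $X^\circ\to V$ is a finite \'etale cover of a manifold with finite fundamental group, so it has $H^1(\cO)=0$. The first higher direct image of $\cO_{X^\circ}\cong\omega_{X^\circ}$ on $V$ is therefore torsion. It is torsion-free by Koll\'ar's theorem \cite[Theorem 2.1]{Ko86}, so it vanishes. Hence $H^1(X^\circ,\cO)=H^1(X^\circ,\omega_{X^\circ})=0$, and $g$ and $\Omega$ lift. This proves the claim.

Choose a surjection $R=\C[[t_1,\dots,t_r]]\to A$. By Theorem \ref{btt}, there are compatible deformations of $X^\circ$ over all the rings $R/\fm^k$ which induce $X_A^\circ$ for large $k$.

Restrict them to a line $t_i=\lambda_it$. By Proposition \ref{flop}, their restrictions to $U^\circ$ extend to $Z_0^\circ$ and $X_1^\circ$. The extensions to $X_1^\circ$ are compatible by Lemma \ref{hartogs}$(i)$, so Proposition \ref{flop} applies to them in turn. Continuing in this way, we reach every member of \eqref{chain0}.

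By Lemma \ref{lines}, the deformations of $U^\circ$ over $R/\fm^k$ also extend to every member. Base change to $A$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}$(i)$]
By Lemma \ref{hartogs}$(i)$, restriction to $U$ identifies the deformations of $X$ over $A$ with a full subgroupoid of the deformations of $U$. The same holds for $X'$. The hypotheses are symmetric, since general fibres of $f$ and $f'$ are birational. So Proposition \ref{formal}, applied in both directions, shows that the two subgroupoids coincide.

By Lemma \ref{hartogs}$(i)$ again, the identification over $U$ extends to the whole open set where $X\dashrightarrow X'$ is an isomorphism. Hence the equivalence does not depend on the chain. It commutes with base change in $A$.
\end{proof}

\subsection{Convergence argument}

\begin{proof}[Proof of Theorem \ref{main}$(ii)$]
Let $S$ and $S'$ be the Kuranishi spaces of $X$ and $X'$. Apply Proposition \ref{formal} to the infinitesimal neighbourhoods of the origin in $S$. This gives a formal deformation over $\widehat S$ of each member of \eqref{chain}.

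The arrows deform as well. Indeed, for an arrow $c:W\to Z_i$ we have $\cO_{Z_{i,A}}=c_*\cO_{W_A}$, because both sides are the direct image of $\cO_{U_A}$. So we obtain a formal deformation of the whole diagram \eqref{chain}.

Each member of \eqref{chain} has a semi-universal analytic deformation \cite{Gra}. Let $P$ be the product of their bases. For each arrow, the morphisms between the two corresponding families are represented by a complex space over $P$, open in a relative Douady space \cite{Po}. Let $Q$ be the germ of the fibre product of these spaces at the point given by \eqref{chain}. It carries an analytic deformation of the diagram, and it has projections to $S$ and $S'$.

By formal versality, our formal diagram is induced by a formal section $\widehat\sigma$ of $Q\to S$. Let $\widehat\rho:\widehat S\to\widehat{S'}$ be its composite with $Q\to S'$. By part $(i)$, the formal deformation of $X'$ over $\widehat S$ is semi-universal. So $\widehat\rho$ is an isomorphism.

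By Artin's approximation theorem \cite{Ar}, there is a holomorphic section $\sigma$ of $Q\to S$ which agrees with $\widehat\sigma$ to first order. Let $\rho:S\to S'$ be its composite with $Q\to S'$. Then $\rho$ is an isomorphism on tangent spaces, so it induces a surjection $\widehat\cO_{S'}\to\widehat\cO_S$. These Noetherian rings are isomorphic through $\widehat\rho$, so the surjection is bijective. Thus $\rho$ is an isomorphism of germs.

Pulling back by $\sigma$ gives a diagram of proper flat families over $S$,
\[
\cX_0\longrightarrow\cZ_0\longleftarrow\cX_1\longrightarrow\cdots\longleftarrow\cX_l .
\]
Here $\cX_0$ is the Kuranishi family of $X$, and $\cX_l$ is the pull-back by $\rho$ of that of $X'$. After shrinking $S$, all fibres are normal and Gorenstein, since these conditions are open.

By flatness, each arrow is an isomorphism near $U$. So the analytic subsets of its source and target where it fails to be an isomorphism meet the central fibres in codimension at least two. By semicontinuity of fibre dimension, the same is true in nearby fibres. The diagram is therefore a chain of simultaneous flops.
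\end{proof}

\section{Unobstructedness of crepant resolutions}\label{sec:crep}

Theorem \ref{btt} also has a purely local consequence. For isolated singularities it is due to Friedman \cite[Proposition 2.1]{Fr} in the case of small resolutions of threefolds, and to Gross \cite[Proposition 3.4]{Gr} for crepant resolutions with normal crossing exceptional divisor; see the discussion in \cite[\S1]{FL}.

\begin{corollary}\label{local}
Let $X$ be a smooth variety with trivial canonical bundle which is projective over an affine variety $Y$. If $H^1(X,\cO_X)=0$, then the deformations of $X$ are unobstructed. This holds in particular for every projective crepant resolution of a normal affine variety with trivial canonical class.
\end{corollary}

\begin{proof}
Embed $Y$ in $\Af^N$, and choose a nowhere vanishing $n$-form $\Omega$ on $X$. Since $H^1(X,\cO_X)=H^1(X,\omega_X)=0$, every deformation of $X$ underlies a deformation of the triple $(X,g,\Omega)$. Theorem \ref{btt} applies. For a crepant resolution, the vanishing of $H^1(X,\omega_X)$ is the Grauert--Riemenschneider theorem.
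\end{proof}

The hypothesis on $H^1(X,\cO_X)$ cannot be dropped. This is why the map $g$ is deformed together with $X$ in Theorem \ref{btt}.

\begin{example}
Let $X=E\times\Af^1$, where $E$ is an abelian surface with linear coordinates $w_1,w_2$, and let $x$ be the coordinate on $\Af^1$. The first-order deformation
\[
\varphi=d\bar w_1\otimes\p_x+d\bar w_2\otimes x\p_x
\]
has $[\varphi,\varphi]=2\,d\bar w_1\wedge d\bar w_2\otimes\p_x$. This class is nonzero in $H^2(X,T_X)$, so $\varphi$ is obstructed. The function $x$ does not lift to this deformation, in agreement with Theorem \ref{btt}.
\end{example}

\end{document}
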